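\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremM*}{Theorem M}
\newtheorem*{theoremELR*}{Theorem ELR}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ep}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\nor}{\operatorname{nor}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\conv}{\operatorname{conv}}
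\newcommand{\INt}{\operatorname{int}}
\newcommand{\rest}{\,\llcorner\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Directions of segments on a convex surface]
{Rectifiability of the set of directions of segments on a convex surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the directions of the line segments in the boundary of a convex body in $\R^d$ form a $(d-2)$-rectifiable set. More precisely, up to an $\cH^{d-2}$-null set they lie on countably many $C^{1,1}$ hypersurfaces of the sphere. Rectifiability was proved by McMinn for $d=3$, whereas for $d\geq4$ the theorem of Ewald, Larman and Rogers gives only $\sigma$-finiteness of the measure. We also prove that the graph of the Clarke subdifferential of any DC function is rectifiable. It follows that WDC sets, like sets with positive reach, have rectifiable normal bundles.
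\end{abstract}

\maketitle

\section{Introduction}

For a convex body $K\subset\R^d$, let $S(K)\subset S^{d-1}$ be the set of all unit vectors parallel to a nondegenerate segment contained in $\partial K$. Klee \cite{Kl57} asked how large this set can be. In dimension three, the answer was given by McMinn \cite{Mc60}; another proof is due to Besicovitch \cite{Be63}.

\begin{theoremM*}[McMinn]
If $K\subset\R^3$ is a convex body, then $S(K)$ can be covered by countably many Lipschitz curves.
\end{theoremM*}

In higher dimensions one has the following classical result of \cite{ELR70} (see also \cite[Section~2.3]{Sch14}).

\begin{theoremELR*}[Ewald, Larman, Rogers]
If $K\subset\R^d$ is a convex body, then $S(K)$ has $\sigma$-finite $(d-2)$-dimensional Hausdorff measure.
\end{theoremELR*}

Theorem~ELR gives the right size of $S(K)$ but, unlike Theorem~M, says nothing about its structure. As far as we know, it has remained open for every $d\geq4$ whether $S(K)$ can contain a purely unrectifiable set of positive $\cH^{d-2}$-measure. Pavlica and Zaj\'\i\v cek \cite{PZ07} related $S(K)$ to the set of tangent hyperplanes to the graph of a DC function on $\R^{d-2}$. (A function is \emph{DC} if it is locally a difference of two convex functions.) They also proved an analogue of Theorem~M for the directions of $(d-2)$-dimensional balls in $\partial K$ which lie in no facet.

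Our main result settles the question in all dimensions, and gives regularity of second order. Throughout, a set is called \emph{$m$-rectifiable} if $\cH^m$-almost all of it is covered by countably many Lipschitz images of $\R^m$.

\begin{theorem}\label{T_main}
Let $K\subset\R^d$ ($d\geq3$) be a convex body. Then there exist $(d-2)$-dimensional $C^{1,1}$ surfaces $\Gamma_j\subset S^{d-1}$, $j\in\N$, and a set $N$ with $\cH^{d-2}(N)=0$ such that
$$S(K)\subset N\cup\bigcup_{j\in\N}\Gamma_j .$$
In particular, $S(K)$ is $(d-2)$-rectifiable.

Moreover, if a segment in $\partial K$ with direction $e\notin N$ lies in a supporting hyperplane with normal vector $\nu$, then $e\in\Gamma_j$ and $\Tan(\Gamma_j,e)=\{e,\nu\}^\perp$ for some $j$.
\end{theorem}

\begin{remark}
The set $N$ cannot be omitted. To see this, take a cone over a planar convex body with a dense set of corners and use the Baire theorem. We do not decide whether $N$ can be omitted for $d\geq4$ if the surfaces $\Gamma_j$ are replaced by Lipschitz images of $\R^{d-2}$.
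\end{remark}

The second part of the theorem has the following geometric consequence.

\begin{corollary}\label{two}
Let $K\subset\R^d$ ($d\geq3$) be a convex body. Then, for $\cH^{d-2}$-almost every $e\in S(K)$, all segments in $\partial K$ with direction $e$ lie in the union of two parallel supporting hyperplanes of $K$.
\end{corollary}

We obtain Theorem~\ref{T_main} from a result on pairs of convex functions $g,h:\R^n\to\R$. For such a pair we set
$$Z(g,h):=\{(x,a-b):\ x\in\R^n,\ a\in\partial g(x),\ b\in\partial h(x)\}\subset\R^{2n}.$$
If $h=0$, this is a Lipschitz manifold by Minty's theorem \cite{Mi62}. For a general DC function $f=g-h$, Pokorn\'y and Rataj \cite{PR13} constructed an integral current representing the graph of $\nabla f$. Fu, Pokorn\'y and Rataj \cite{FPR17} proved, by the method of \cite{ELR70}, that the graph of the Clarke subdifferential $\partial f$ has locally finite $n$-dimensional upper Minkowski content. These results do not yield rectifiability, since the support of an integral current may be much larger than the rectifiable set which carries its mass.

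\begin{theorem}\label{T_DC}
Let $g,h:\R^n\to\R$ be convex and $f:=g-h$.
\begin{enumerate}
\item[{\rm (i)}] The set $Z(g,h)$ is $n$-rectifiable.
\item[{\rm (ii)}] There exist $C^{1,1}$ functions $w_j:\R^n\to\R$, $j\in\N$, and an $\cH^n$-null set $N\subset\R^{n+1}$ with the following property. If $(x,p)\in Z(g,h)$ and $(p,\la x,p\ra-f(x))\notin N$, then for some $j$,
$$w_j(p)=\la x,p\ra-f(x)\quad\text{and}\quad\nabla w_j(p)=x.$$
\end{enumerate}
\end{theorem}

Recall that a compact set $A\subset\R^d$ is \emph{WDC} if $A=f^{-1}(0)$ for a DC function $f\geq0$ having $0$ as a weakly regular value. Such an $f$ is called an \emph{aura} of $A$. This class contains all compact sets with positive reach. The normal cycle of $A$ is supported in the \emph{normal bundle}
$$\nor f:=\{(x,p/|p|):\ f(x)=0,\ 0\neq p\in\partial f(x)\},$$
see \cite{PR13,FPR17}.

\begin{corollary}\label{WDC}
Let $f:\R^d\to\R$ ($d\geq2$) be a DC function. Then the graph of its Clarke subdifferential is $d$-rectifiable. If $f\geq0$, then $\nor f$ is $(d-1)$-rectifiable. In particular, the support of the normal cycle of any compact WDC set in $\R^d$ is $(d-1)$-rectifiable.
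\end{corollary}

The use of Whitney's theorem in the last step of the proof follows the recent article of Rataj and Zaj\'\i\v cek \cite[Sections~3 and~4]{RZ25}, who cover a set with positive reach by countably many $C^{1,1}$ surfaces. They split the set according to the dimension of the tangent cone and use simplices of controlled fullness to show that the span of this cone varies in a Lipschitz way. Together with Federer's quadratic inequality, this is exactly what Whitney's $C^{1,1}$ extension theorem requires. We split $Z(g,h)$ according to the dimension of the subdifferentials, express their span by means of a simplex with a fixed projection (Lemma~\ref{strata}), and finish with the same two conditions of Whitney.

The main difficulty is that we have no analogue of Federer's inequality, and the sets on which convexity controls the gradient need not contain any full simplex of comparable diameter. We normalize these sets by affine changes of coordinates, and then use a blow-up and a degree argument for the perturbed functions $f+\ep(g+h)$. This shows that the current of \cite{PR13} has nonzero multiplicity at almost every point of $Z(g,h)$ over which $g$ and $h$ are differentiable (Proposition~\ref{key}). Both of Whitney's conditions are derived from this fact.

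Section~2 collects notation and known facts. Section~3 contains a version of the cap covering lemma of \cite{ELR70}. Proposition~\ref{key} is proved in Section~4, and the results stated above are deduced in Section~5.

\section{Preliminaries}

\subsection{Basic definitions}

We write $B$ for the closed unit ball of $\R^n$ and $B(x,r)$ for an open ball. The Lebesgue measure of $A\subset\R^n$ is $|A|$, and $A^\circ$ is the polar set. The operator norm is $\|\cdot\|$. Points of $\R^{2n}$ are written as pairs, and $\pi(x,p):=x$. The letter $c$ denotes positive constants which depend only on $n$ and may change from line to line. A $C^{1,1}$ \emph{surface} is a set which is locally the graph of a mapping with Lipschitz derivative.

By John's theorem, for every origin-symmetric convex body $M\subset\R^n$ there is a positive definite symmetric matrix $A$ with $AB\subset M\subset\sqrt n\,AB$. The same theorem shows that every convex body $D$ contains a translate of $\frac1{2n}(D-D)$. A maximal $\rho$-separated subset gives the following estimate for origin-symmetric convex bodies $D$:
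\begin{equation}\label{cover}
\text{if }D\supset\rho B,\text{ then $D$ is covered by at most }c|D|\rho^{-n}\text{ balls of radius }\rho.
\end{equation}

\subsection{Convex functions}

The \emph{Monge--Amp\`ere measure} of a convex function $u$ is the Radon measure $E\mapsto|\partial u(E)|$. It has density $\det D^2u$ if $u$ is smooth. For the next fact, see \cite[Theorem~24.5]{Ro70} and \cite[Chapter~1]{Gu01}.

\begin{fact}\label{usc}
Let convex functions $u_k$ converge to $u$ locally uniformly on an open convex set $\Omega$. If $x_k\to x\in\Omega$ and $q_k\in\partial u_k(x_k)$, then $(q_k)$ is bounded and its cluster points belong to $\partial u(x)$. The Monge--Amp\`ere measures of $u_k$ converge weakly to that of $u$.
\end{fact}

\begin{notation}\label{not}
Given convex $g,h:\R^n\to\R$, we set
$$f:=g-h,\qquad u:=g+h,\qquad Z:=Z(g,h).$$
The set $Z$ is closed. Let $\Reg$ be the Borel set of points where both $g$ and $h$ are differentiable. Put $G(x):=(x,\nabla f(x))$ for $x\in\Reg$, and call
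$$Z_0=Z_0(g,h):=G(\Reg)=Z\cap\pi^{-1}(\Reg)$$
the \emph{regular part} of $Z$. Adding $|x|^2/2$ to both $g$ and $h$ changes none of $f$, $Z$, $Z_0$. So we always assume that $g-|x|^2/2$ and $h-|x|^2/2$ are convex. The Monge--Amp\`ere measure of $u$ is denoted by $\mu$.
\end{notation}

\subsection{Measures, currents and Whitney's theorem}

We use the area and coarea formulas on rectifiable sets \cite[3.2.20, 3.2.22]{Fed69} and the following standard facts (see \cite[2.10.19, 2.10.25, 4.2.17]{Fed69}).

\begin{fact}\label{gmt}
Let $A\subset\R^{2n}$ be a Borel set whose bounded parts have finite $\cH^n$-measure.
\begin{enumerate}
\item[{\rm (i)}] If $\cH^n(A)>0$, there are a compact $A'\subset A$ with $\cH^n(A')>0$ and $\Lambda>0$ such that $\cH^n(A'\cap B(\zeta,r))\leq\Lambda r^n$ for all balls $B(\zeta,r)$.
\item[{\rm (ii)}] If $P:\R^{2n}\to\R^n$ is linear, then for almost every $p\in\R^n$ all bounded subsets of $A\cap P^{-1}(p)$ are finite.
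\item[{\rm (iii)}] A sequence of locally integral $n$-currents without boundary and with locally uniformly bounded masses has a subsequence converging weakly to a locally integral current without boundary.
\end{enumerate}
\end{fact}

The $C^{1,1}$ version of Whitney's extension theorem reads as follows (see \cite[Chapter~VI]{St70}).

\begin{fact}\label{Wh}
Let $D\subset\R^n$, $w:D\to\R$, $X:D\to\R^n$ and $\Lambda>0$. Suppose that for all $p,p'\in D$,
\begin{align}
|X(p')-X(p)|&\leq\Lambda|p'-p|,\label{W1}\\
|w(p')-w(p)-\la X(p),p'-p\ra|&\leq\Lambda|p'-p|^2.\label{W2}
\end{align}
Then $w$ has a $C^{1,1}$ extension to $\R^n$ whose gradient equals $X$ on $D$.
\end{fact}

It will be applied through the next lemma, which goes back to Calder\'on and Zygmund \cite{CZ61}. We include the short proof.

\begin{lemma}\label{BH}
Let $V\subset\R^n$ be an open ball, $w\in W^{1,1}(V)$ and $\nabla w\in BV(V)$. Then there are $C^{1,1}$ functions $w_j$ on $\R^n$ such that for almost every $p\in V$ we have $w_j(p)=w(p)$ and $\nabla w_j(p)=\nabla w(p)$ for some $j\in\N$.
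\end{lemma}

\begin{proof}
Using cut-off functions, we can assume that $w\in W^{1,1}(\R^n)$ and that $D^2w$ is a finite measure. Let $D_j$ be the set of Lebesgue points $p$ of $w$ and $\nabla w$ such that $|D^2w|(B(p,r))\leq jr^n$ for all $r>0$. The sets $D_j$ cover almost all of $\R^n$.

For $p\in D_j$, let $\ell_{p,r}$ be the affine function whose value at $p$ and gradient are the means of $w$ and $\nabla w$ over $B(p,r)$. Two applications of the Poincar\'e inequality give $\int_{B(p,r)}|w-\ell_{p,r}|\leq cjr^{n+2}$. Hence the values at $p$ of $\ell_{p,r}$ and $\ell_{p,r/2}$ differ by at most $cjr^2$, and their gradients by at most $cjr$. Summing over dyadic radii, we get
$$\int_{B(p,r)}|w-\ell_p|\leq cjr^{n+2},\quad\text{where }\ \ell_p:=w(p)+\la\nabla w(p),\cdot-p\ra.$$
If $p,p'\in D_j$ and $r=|p'-p|$, it follows that $\int_{B(p',r)}|\ell_p-\ell_{p'}|\leq cjr^{n+2}$. As $\ell_p-\ell_{p'}$ is affine, \eqref{W1} and \eqref{W2} hold on $D_j$ with $X=\nabla w$ and $\Lambda=cj$. Now apply Fact~\ref{Wh}.
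\end{proof}

\section{Sections of $u$ and coverings of $Z$}

The results of this section are variants of known facts on Macbeath regions and cap coverings (see \cite{ELR70} and \cite{FPR17}). We prove them in the form we need. Notation~\ref{not} is used.

For $x\in\R^n$ and $t>0$ define the \emph{section}
$$M(x,t):=\{z\in\R^n:\ u(x+z)+u(x-z)-2u(x)\leq t\}.$$
The second difference in this formula is a convex even function of $z$. It vanishes at $0$ and is at least $2|z|^2$. Thus $M(x,t)$ is an origin-symmetric convex body, and
\begin{equation}\label{small}
M(x,t)\subset\sqrt t\,B\subset tM(x,t)^\circ.
\end{equation}

\begin{lemma}\label{sec}
Let $M=M(x,t)$ and $a\in\partial g(x)$.
\begin{enumerate}
\item[{\rm (i)}] We have $0\leq g(x+z)-g(x)-\la a,z\ra\leq t$ for $z\in M$, and $\partial g(y)\subset a+2tM^\circ$ for $y\in x+\frac12M$. The analogous statements hold for $h$ and $u$.
\item[{\rm (ii)}] If $y\in x+\frac18M$, then $\frac14M\subset M(y,t)\subset4M$.
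\end{enumerate}
\end{lemma}

\begin{proof}
The function $\bar g:=g-g(x)-\la a,\cdot-x\ra$ is nonnegative. For $z\in M$ we have $\bar g(x+z)+\bar g(x-z)\leq t$, since $h$ is convex. This gives the first claim. If $y\in x+\frac12M$, $a'\in\partial g(y)$ and $z\in M$, then
$$\la a'-a,z/2\ra\leq\bar g(y+z/2)-\bar g(y)\leq t.$$
The same argument applies to $h$ and $u$, and (i) follows.

By (i), if $y\in x+\frac12M$ and $z\in\frac12M$, then $u(y+z)+u(y-z)-2u(y)\leq2t$. So $z/2\in M(y,t)$, that is, $\frac14M\subset M(y,t)$. If $y\in x+\frac18M$, this gives $x\in y+\frac12M(y,t)$, and we can exchange the roles of $x$ and $y$.
\end{proof}

\begin{definition}
Put $\lambda:=1/272$. A \emph{$t$-net} of a nonempty compact set $E\subset\R^n$ is a maximal set $\{x_j\}\subset E$ for which the sets $x_j+\lambda M(x_j,t)$ are pairwise disjoint. We then write $M_j:=M(x_j,t)$ and $v_j:=|tM_j^\circ|$.
\end{definition}

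For fixed $t$, the sections $M(x,t)$, $x\in E$, contain a common ball. So $t$-nets exist and are finite.

\begin{lemma}\label{net}
Let $\emptyset\neq E\subset\R^n$ be compact. There are compact sets $Q_t$, $t>0$, which decrease to $\partial u(E)$ as $t\searrow0$, such that for every $t$-net $\{x_j\}$ of $E$,
\begin{enumerate}
\item[{\rm (i)}] the sets $x_j+\frac1{16}M_j$ cover $E$,
\item[{\rm (ii)}] each point of $\R^n$ lies in at most $c$ of the sets $x_j+\frac18M_j$,
\item[{\rm (iii)}] $\sum_jv_j\leq c|Q_t|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in E$, then $x+\lambda M(x,t)$ meets some $x_j+\lambda M_j$. Lemma~\ref{sec}~(ii), used twice, gives $M(x,t)\subset16M_j$. So $x\in x_j+17\lambda M_j$, which is (i).

If $z\in x_j+\frac18M_j$, then by the same lemma $x_j+\lambda M_j$ is a subset of $z+M(z,t)$ of measure at least $(\lambda/4)^n|M(z,t)|$. This proves (ii).

For (iii), let $u^*$ be the Legendre transform of $u$, and set
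\begin{align*}
W(x,q)&:=u(x)+u^*(q)-\la x,q\ra\geq0,\\
Q_t&:=\{q:\ W(x,q)\leq t\text{ for some }x\in E\}.
\end{align*}
The sets $Q_t$ are compact. Their intersection is $\partial u(E)$, because $W(x,q)=0$ if and only if $q\in\partial u(x)$.

We claim that for each $j$ there is $q_j$ such that
\begin{equation}\label{qj}
W(x_j,\cdot)\leq t\quad\text{on }\ q_j+\tfrac t{4n}M_j^\circ.
\end{equation}
Choose $q^0\in\partial u(x_j)$, and put $\bar u(z):=u(x_j+z)-u(x_j)-\la q^0,z\ra$ and $S:=\{\bar u\leq t\}$. Let $e\in tS^\circ$. Then $\la e,z\ra\leq t$ for $z\in S$, and $\la e,z\ra\leq\bar u(z)$ for $z\notin S$ by convexity. Hence
$$W(x_j,q^0+e)=\sup_z\,(\la e,z\ra-\bar u(z))\leq t.$$
Further, $S\cap(-S)\subset2M_j$, so $\frac12M_j^\circ\subset\conv(S^\circ\cup(-S^\circ))\subset S^\circ-S^\circ$. Therefore $S^\circ$ contains a translate of $\frac1{4n}M_j^\circ$, and \eqref{qj} follows.

The sets $D_j:=q_j+\frac t{8n}M_j^\circ$ lie in $Q_t$ and have measure $(8n)^{-n}v_j$. It remains to show that they have bounded overlap. Fix $q$ and put $\Sigma:=\{x:W(x,q)\leq3t\}$. Suppose that $q\in D_j$. For $z\in M_j$ we have
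$$W(x_j+z,q)+W(x_j-z,q)\leq2W(x_j,q)+t\leq3t,$$
so $x_j+M_j\subset\Sigma$. For $x\in\Sigma$ and $e\in\frac t{8n}M_j^\circ$ we get from \eqref{qj}
$$\la x-x_j,e\ra=W(x,q)+W(x_j,q+e)-W(x,q+e)-W(x_j,q)\leq4t,$$
so $\Sigma\subset x_j+32nM_j$. Thus the disjoint sets $x_j+\lambda M_j$ with $q\in D_j$ lie in $\Sigma$ and have measure at least $(\lambda/32n)^n|\Sigma|$. There are at most $c$ of them.
\end{proof}

\begin{corollary}\label{mink}
\begin{enumerate}
\item[{\rm (i)}] If $E$ is compact, then $Z\cap\pi^{-1}(E)$ can be covered by $O(r^{-n})$ balls of radius $r$ as $r\to0$.
\item[{\rm (ii)}] $\cH^n(Z\cap\pi^{-1}(E))\leq c\mu(E)$ for every Borel set $E\subset\R^n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $E$ be compact. By Lemma~\ref{sec}~(i) and Lemma~\ref{net}~(i), $Z\cap\pi^{-1}(E)$ is covered by translates of the sets $M_j\times4tM_j^\circ$. By \eqref{cover}, \eqref{small} and Lemma~\ref{net}~(iii), it is therefore covered by at most $c|Q_t|t^{-n/2}$ balls of radius $2\sqrt t$. Since $|Q_t|\to\mu(E)$, we obtain (i), and also (ii) for compact $E$. The general case of (ii) follows by inner regularity.
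\end{proof}

\section{Structure of the regular part $Z_0$}

\subsection{The key proposition and some auxiliary notions}\label{ss41}

Let $g^\delta,h^\delta,f^\delta,u^\delta$ denote standard mollifications, and let $T_\delta$ be the current of integration over the graph of $\nabla f^\delta$. The matrix $H:=D^2u^\delta$ satisfies $H\geq I$ and $-H\leq D^2f^\delta\leq H$. Multiplying by $H^{-1/2}$ on both sides, we see that
\begin{equation}\label{det}
|\det(D^2f^\delta+\ep D^2u^\delta+C)|\leq(1+|\ep|+\|C\|)^n\det D^2u^\delta
\end{equation}
for each $\ep\in\R$ and each real or complex $n\times n$ matrix $C$.

For $\ep=0$ and $C=\sqrt{-1}\,I$, the left hand side of \eqref{det} is the area element of the graph of $\nabla f^\delta$. So, by Facts~\ref{usc} and~\ref{gmt}~(iii), the currents $T_\delta$ converge along a sequence $\delta\to0$ to a locally integral current $T$ with
$$\partial T=0\quad\text{and}\quad\spt T\subset Z.$$
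This is the differential cycle of $f$ from \cite{Fu89,PR13}. Its mass measure has the form $\|T\|=\theta\,\cH^n\rest\cR$, where $\cR\subset Z$ is an $n$-rectifiable Borel set and $\theta\geq1$ is integer-valued.

\begin{proposition}\label{key}
We have $\cH^n(Z_0\setminus\cR)=0$. In particular, $Z_0$ is $n$-rectifiable.
\end{proposition}

From now on $C$ is a real matrix, not necessarily symmetric. The determinant on the left of \eqref{det} is a polynomial in $(\ep,C)$ of degree at most $n$. Its coefficients are bounded by $c\det D^2u^\delta$, and the coefficient of $\ep^n$ is $\det D^2u^\delta$. After passing to a subsequence, which we keep fixed, we have
\begin{equation}\label{J}
\det(D^2f^\delta+\ep D^2u^\delta+C)\,dx\ \to\ J_x(\ep,C)\,d\mu(x)\quad\text{weakly}
\end{equation}
for all $\ep$ and $C$. Here $J_x$ is a polynomial whose coefficients are bounded Borel functions of $x$, and
\begin{equation}\label{monic}
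J_x(\cdot,C)\text{ is monic of degree }n\text{ for all }x\text{ and }C.
\end{equation}
The measure $J_x(0,C)\,d\mu(x)$ is the image under $\pi$ of the signed measure $T\rest\bigwedge_i d(p+Cx)_i$. Consequently, for Borel sets $E$,
\begin{equation}\label{zero}
\|T\|(\pi^{-1}(E))=0\ \implies\ J_x(0,\cdot)\equiv0\ \text{ for $\mu$-almost every }x\in E.
\end{equation}

The strategy is as follows. If Proposition~\ref{key} fails, then for small $\ep\neq0$ the mapping $\nabla f+\ep\nabla u+Cx$ has, on suitable sections, a small and almost constant nonzero Jacobian with respect to $\mu$. For a well chosen $C$ it also has a local degree on a ball which, after rescaling, does not depend on $\ep$. This degree can be neither zero nor a nonzero integer. The combination of a blow-up with a topological stability argument is familiar from the theory of Lipschitz and regular mappings (cf.\ \cite{BK02}). The averaging over $C$ follows Kaufman's proof of the projection theorem \cite{Ka68}.

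\subsection{A degree formula}

For $|\ep|<1$ we write $f_\ep:=f+\ep u$ and $Z^\ep:=Z((1+\ep)g,(1-\ep)h)$.

\begin{lemma}\label{degree}
Let $|\ep|<1$, $\|C\|\leq1$, and let $E\subset\Reg$ be compact. Let $U,V\subset\R^n$ be bounded open sets with $V$ connected, and suppose that
\begin{equation}\label{avoid}
p+Cx\notin\overline V\quad\text{whenever }(x,p)\in Z^\ep\text{ and }x\in\partial U.
\end{equation}
Then for each $\vf\in C_c(V)$ with $0\leq\vf\leq1$ there is an integer $m$ such that
$$\Big|\,m\int\vf-\int_{E\cap U}\vf(\nabla f_\ep(x)+Cx)\,J_x(\ep,C)\,d\mu(x)\Big|\leq3^n\mu(U\setminus E).$$
\end{lemma}

\begin{proof}
Put $\Phi_\delta(x):=\nabla f^\delta(x)+\ep\nabla u^\delta(x)+Cx$ and $Y:=\{(x,p+Cx):(x,p)\in Z^\ep\}$. Let $\sigma_\delta$ be the image of the signed measure $\det D\Phi_\delta\,dx$ under $x\mapsto(x,\Phi_\delta(x))$. By \eqref{det}, \eqref{J} and Fact~\ref{usc}, a subsequence of $(\sigma_\delta)$ converges weakly to a signed measure $\sigma$ supported in $Y$, and
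$$\pi_\#\sigma=J_\cdot(\ep,C)\mu,\qquad\pi_\#|\sigma|\leq3^n\mu.$$

By \eqref{avoid} and Fact~\ref{usc}, there is a neighbourhood $U_1$ of $\partial U$ such that $U_1\times\overline V$ meets neither $Y$ nor, for small $\delta$, the graph of $\Phi_\delta$. Take $\chi\in C_c(U)$ with $0\leq\chi\leq1$ and $\chi=1$ on $U\setminus U_1$. For small $\delta$, the integral formula for the Brouwer degree gives
$$\int\chi(x)\vf(p)\,d\sigma_\delta=\int_U(\vf\circ\Phi_\delta)\det D\Phi_\delta=\deg(\Phi_\delta,U,V)\int\vf.$$
In the limit, $\int_{\pi^{-1}(U)}\vf(p)\,d\sigma=m\int\vf$ for some integer $m$.

Over $E$, the set $Y$ is the graph of $x\mapsto\nabla f_\ep(x)+Cx$. So the part of the last integral over $E\cap U$ is the integral in the statement. The remaining part is at most $3^n\mu(U\setminus E)$ in absolute value.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

Suppose that $\cH^n(Z_0\setminus\cR)>0$. We reach a contradiction in five steps.

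\smallskip
\emph{Step 1: the set $E$.}
Apply Fact~\ref{gmt}~(i) to $Z_0\setminus\cR$, and let $A'$ be the resulting compact set. By Corollary~\ref{mink}~(ii), the nonzero measure $\pi_\#(\cH^n\rest A')$ has a density with respect to $\mu$. Choose a compact set $E\subset\pi(A')\subset\Reg$ with $\mu(E)>0$ on which this density is bounded away from zero. Then, for some $\Lambda>0$,
\begin{equation}\label{frost0}
\mu(E\cap G^{-1}(B(\zeta,r)))\leq\Lambda r^n\quad\text{for all }\zeta\in\R^{2n},\ r>0.
\end{equation}
The set $Z\cap\pi^{-1}(E)=G(E)$ does not meet $\cR$, so \eqref{zero} applies. By Lusin's theorem we can make $E$ smaller, keeping it compact and of positive $\mu$-measure, so that
\begin{equation}\label{cont}
J_x(0,\cdot)\equiv0\text{ for }x\in E,\text{ and the coefficients of $J_x$ are continuous on }E.
\end{equation}
From \eqref{frost0} and \eqref{cover} we obtain
\begin{equation}\label{frost}
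\mu\{x\in E:\ |x-x'|\leq\rho,\ \nabla f(x)\in p'+D\}\leq c\Lambda|D|
\end{equation}
for all $x',p'\in\R^n$, $\rho>0$ and all origin-symmetric convex bodies $D\supset\rho B$.

\smallskip
\emph{Step 2: choice of sections.}
For a $t$-net $\{x_j\}$ of $E$ put
$$\alpha_j:=\mu(E\cap(x_j+\tfrac1{16}M_j)),\quad\beta_j:=\mu((x_j+\tfrac18M_j)\setminus E),\quad\omega:=t+\sum_j\beta_j.$$
By Lemma~\ref{net}~(ii) and \eqref{small}, $\omega\leq t+c\mu((E+\sqrt tB)\setminus E)$, which tends to $0$ with $t$. For small $t$, Lemma~\ref{net}~(iii) and (i) give
$$\sum_j\Big(v_j+\frac{\mu(E)}\omega\beta_j\Big)\leq c\mu(E)\leq c\sum_j\alpha_j.$$
So some index $j$ satisfies $v_j+\mu(E)\beta_j/\omega\leq c\alpha_j$. Also, $\alpha_j\leq\mu(x_j+\frac12M_j)\leq cv_j$ by Lemma~\ref{sec}~(i).

Thus there are $t_k\to0$ and $x_k\in E$ such that, with $M_k:=M(x_k,t_k)$, $v_k:=|t_kM_k^\circ|$ and $E_k:=E\cap(x_k+\frac1{16}M_k)$,
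\begin{equation}\label{good}
\frac{v_k}c\leq\mu(E_k)\leq\mu(x_k+\tfrac12M_k)\leq cv_k,\qquad\frac{\mu((x_k+\frac18M_k)\setminus E)}{v_k}\to0.
\end{equation}

\smallskip
\emph{Step 3: rescaling.}
Choose positive definite symmetric matrices $A_k$ with $A_kB\subset M_k\subset\sqrt n\,A_kB$, and put
$$L_k:=A_k/\sqrt{t_k},\qquad\kappa_k:=\det(A_k/t_k).$$
Then $\|L_k\|\leq1$ by \eqref{small}, and $1/c\leq\kappa_kv_k\leq c$. Define
$$g_k(y):=t_k^{-1}\big(g(x_k+A_ky)-g(x_k)-\la\nabla g(x_k),A_ky\ra\big),$$
and define $h_k$ and $u_k$ in the same way. The corresponding coordinates in $\R^{2n}$ are
$$\zeta=(y,\eta)=\Psi_k(x,p):=\big(A_k^{-1}(x-x_k),\ t_k^{-1}A_k(p-\nabla f(x_k))\big).$$
By Lemma~\ref{sec}~(i), the functions $g_k,h_k,u_k$ take values in $[0,1]$ on $A_k^{-1}M_k$. Their subgradients on $\frac12A_k^{-1}M_k$ have norm at most $2$. Put
$$\nu_k:=\kappa_k\,(\Psi_k\circ G)_\#(\mu\rest E_k).$$
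These measures are supported in a fixed compact set, and their masses lie between $1/c$ and $c$ by \eqref{good}.

After passing to a subsequence we can assume the following:
\begin{itemize}
\item $x_k\to x_*\in E$ and $L_k\to L$;
\item $A_k^{-1}M_k\to M_*$ in the Hausdorff metric, where $B\subset M_*\subset\sqrt nB$;
\item $g_k\to g_*$ and $h_k\to h_*$ locally uniformly on $\INt M_*$;
\item $\nu_k\to\nu$ weakly, where $\nu\neq0$ and $\pi(\spt\nu)\subset\frac1{16}M_*$.
\end{itemize}
Let
$$Z_*:=\{(y,a-b):\ y\in\tfrac14M_*,\ a\in\partial g_*(y),\ b\in\partial h_*(y)\}.$$
The restrictions of $g_*$ and $h_*$ to $\frac12M_*$ are Lipschitz, so they have finite convex extensions to $\R^n$. Corollary~\ref{mink}~(i), applied to these extensions, shows that
\begin{equation}\label{Zstar}
Z_*\text{ is covered by }O(r^{-n})\text{ balls of radius $r$ centred in }Z_*,\quad r\to0.
\end{equation}

\smallskip
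\emph{Step 4: a projection with a small fibre.}
Let $\gamma$ be the uniform probability measure on the matrices $C$ with all entries in $[-\frac1n,\frac1n]$. These matrices satisfy $\|C\|\leq1$. Put
$$\Pi_{k,C}(y,\eta):=\eta+L_kCL_ky,\qquad\Pi_C(y,\eta):=\eta+LCLy,$$
and note that
\begin{equation}\label{conj}
\Pi_{k,C}(\Psi_k(x,p))=t_k^{-1}A_k\big(p+Cx-\nabla f(x_k)-Cx_k\big).
\end{equation}
We claim that for all $k$, all $\zeta'=(y',\eta')\in Z_*$ and $0<r<\frac12$,
\begin{equation}\label{log}
(\gamma\otimes\nu_k)\{(C,\zeta):\ |\Pi_{k,C}(\zeta-\zeta')|\leq r\}\leq c\Lambda r^n\log(1/r).
\end{equation}

For $\zeta=(y,\eta)\in\spt\nu_k$ write $z:=L_k(y-y')$, so that $|z|\leq2\sqrt n$. Divide these points $\zeta$ into at most $c\log(1/r)$ classes. The first class is $\{|z|\leq R\}$ with $R=r$. The others are $\{R/2<|z|\leq R\}$ with $R=2r,4r,\dots$ It suffices to show that each class contributes at most $c\Lambda r^n$ to \eqref{log}.

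The inequality inside \eqref{log} reads $|\eta-\eta'+L_kCz|\leq r$. In the class with parameter $R$ it implies $\eta-\eta'\in D_R:=RL_kB+rB$. Let $l_1,\dots,l_n\in(0,1]$ be the eigenvalues of $L_k$. We apply \eqref{frost} with $(x',p')=\Psi_k^{-1}(\zeta')$, $\rho=R\sqrt{t_k}$ and $D=t_kA_k^{-1}D_R\supset\rho B$. Since $x-x'=\sqrt{t_k}\,z$ and $\kappa_k|D|=|D_R|$, we get
\begin{equation}\label{class}
\nu_k\{|z|\leq R,\ \eta-\eta'\in D_R\}\leq c\Lambda|D_R|\leq c\Lambda\prod_{i=1}^n(Rl_i+r).
\end{equation}
This settles the first class.

Now fix $\zeta$ with $R/2<|z|\leq R$. The random vector $Cz$ lies in $RB$. Its coordinates are independent and have densities at most $c/R$, so $Cz$ has density at most $cR^{-n}$. The set $\{\xi\in RB:|\eta-\eta'+L_k\xi|\leq r\}$ lies in a box with sides $2\min\{R,r/l_i\}\leq4Rr/(Rl_i+r)$. Hence
$$\gamma\{C:\ |\eta-\eta'+L_kCz|\leq r\}\leq c\prod_{i=1}^n\frac r{Rl_i+r}.$$
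Together with \eqref{class} and Fubini's theorem, this proves \eqref{log}.

We have $\Pi_{k,C}\to\Pi_C$ uniformly on bounded sets of pairs $(C,\zeta)$, and the measure of an open set is lower semicontinuous under weak convergence. So \eqref{log}, used with $4r$ in place of $r$, gives
$$(\gamma\otimes\nu)\{(C,\zeta):\ |\Pi_C(\zeta-\zeta')|<3r\}\leq c\Lambda r^n\log(1/r)$$
for $\zeta'\in Z_*$ and $0<r<\frac18$.

For each $r=2^{-i}$ fix a covering as in \eqref{Zstar}. Let $N_r(C,\zeta)$ be the number of its centres $\zeta'$ with $|\Pi_C(\zeta-\zeta')|<3r$. Since $\|\Pi_C\|\leq2$, the fibre
$$F(C,\zeta):=\{\zeta''\in Z_*:\ \Pi_C\zeta''=\Pi_C\zeta\}$$
is covered by $N_r(C,\zeta)$ balls of radius $r$. Moreover,
$$\int rN_r\,d(\gamma\otimes\nu)=O(r\log(1/r))\to0.$$
By Fatou's lemma, $\cH^1(F(C,\zeta))=0$ for $(\gamma\otimes\nu)$-almost every $(C,\zeta)$.

Fix one such pair $(C,\zeta_0)$ with $\zeta_0=(y_0,\eta_0)\in\spt\nu$, and put $\xi_0:=\Pi_C\zeta_0$. The set $\pi(F(C,\zeta_0))$ misses almost every sphere centred at $y_0$. So there is an open ball $U_*$ centred at $y_0$ such that $\overline{U_*}\subset\INt\frac18M_*$ and
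\begin{equation}\label{miss}
\xi_0\notin\Pi_C(Z_*\cap\pi^{-1}(\partial U_*)).
\end{equation}

\smallskip
\emph{Step 5: the degree.}
By \eqref{miss}, Fact~\ref{usc} and compactness, there is $s\in(0,1)$ such that for all $|\ep|\leq s/2$ and all $k\geq1/s$,
\begin{equation}\label{far}
\big|\Pi_{k,C}\big(y,(1+\ep)a-(1-\ep)b\big)-\xi_0\big|>4s
\end{equation}
whenever $y\in\partial U_*$, $a\in\partial g_k(y)$ and $b\in\partial h_k(y)$. Fix $\vf_*\in C_c(B(\xi_0,4s))$ with $0\leq\vf_*\leq1$ and $\vf_*=1$ on $B(\xi_0,3s)$. Note that $\vf_*$ does not depend on $\ep$ or $k$.

Let $|\ep|\leq s/2$, and put
$$U_k:=x_k+A_kU_*,\qquad\Theta_k(p):=t_k^{-1}A_k(p-\nabla f_\ep(x_k)-Cx_k).$$
For large $k$ we have $U_k\subset x_k+\frac18M_k$. By \eqref{far}, Lemma~\ref{degree} applies with $U=U_k$, $V=\Theta_k^{-1}(B(\xi_0,4s))$ and $\vf=\vf_k:=\vf_*\circ\Theta_k$. Here $\kappa_k\int\vf_k=\int\vf_*$. Set
$$I_k:=\kappa_k\int_{E\cap U_k}\vf_k(\nabla f_\ep(x)+Cx)\,d\mu(x).$$
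By \eqref{good}, $I_k\leq c_1$ for a constant $c_1$ depending only on $n$.

For a lower bound, let $x\in E\cap U_k$ and $\zeta=(y,\eta):=\Psi_k(G(x))$. Then \eqref{conj} gives
$$\Theta_k(\nabla f_\ep(x)+Cx)=\Pi_{k,C}\zeta+\ep\nabla u_k(y),$$
and $|\ep\nabla u_k(y)|\leq s$. So, for large $k$, the integrand of $I_k$ equals $1$ whenever $\zeta$ belongs to the open set
$$\Omega:=\{\zeta\in\pi^{-1}(U_*):\ |\Pi_C\zeta-\xi_0|<s\}.$$
Since $\zeta_0\in\Omega\cap\spt\nu$, we obtain $\liminf_kI_k\geq\nu(\Omega)>0$.

The sets $U_k$ shrink to $x_*$. By \eqref{cont}, the supremum of $|J_x(\ep,C)-J_{x_*}(\ep,C)|$ over $x\in E\cap U_k$ therefore tends to $0$. We multiply the inequality of Lemma~\ref{degree} by $\kappa_k$ and use the last part of \eqref{good}. This gives integers $m_k$ with
\begin{equation}\label{final}
m_k\int\vf_*-J_{x_*}(\ep,C)\,I_k\to0,\qquad k\to\infty.
\end{equation}

By \eqref{monic} and \eqref{cont}, $J_{x_*}(\cdot,C)$ is a nonzero polynomial which vanishes at $0$. So we can choose $\ep\in(0,s/2]$ with
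$$0<|J_{x_*}(\ep,C)|<\frac1{2c_1}\int\vf_*.$$
Then \eqref{final} and the two bounds on $I_k$ give $0<|m_k|<1$ for large $k$. This contradiction completes the proof.\qed

\section{Covering by $C^{1,1}$ surfaces}

For $0\leq k\leq n$ we write points of $\R^{2n}$ as $\zeta=((y,s),(\xi,\sigma))$, where $y,\xi\in\R^{n-k}$ and $s,\sigma\in\R^k$. Given a function $f$ on $\R^n$, we put
$$X_k(\zeta):=(y,-\sigma),\qquad P_k(\zeta):=(\xi,s),\qquad\tau_{k,f}(\zeta):=\la y,\xi\ra-f(y,s).$$
The mapping $(X_k,P_k)$ is a linear isometry of $\R^{2n}$. For $k=0$ it is the identity, and $\tau_{0,f}(x,p)=\la x,p\ra-f(x)$.

\subsection{Reduction to regular parts}

The next lemma resembles the simplex argument of \cite{RZ25}. The construction of the functions $\phi_i$ in its proof goes back to Zaj\'\i\v cek's covering of the singular points of a convex function by DC surfaces \cite{Za79}.

\begin{lemma}\label{strata}
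The set $Z(g,h)$ is a union of countably many sets $Y$ with the following property. After a permutation of the coordinates of $\R^n$, there are $0\leq k\leq n$, $p_0\in\R^n$ and convex functions $\tilde g,\tilde h:\R^n\to\R$ such that each $(x,p)\in Y$ satisfies
\begin{equation}\label{red}
x=X_k(\zeta),\qquad p=P_k(\zeta)+p_0,\qquad\la x,p\ra-f(x)=\tau_{k,\tilde g-\tilde h}(\zeta)
\end{equation}
for some $\zeta\in Z_0(\tilde g,\tilde h)$.
\end{lemma}

\begin{proof}
Replacing $(g,h)$ by $(2g+h,g+2h)$ preserves $f$ and can only enlarge $Z$. So we can assume that for each $x$ the affine hulls of $\partial g(x)$ and $\partial h(x)$ are translates of the same linear space $N(x)$. The points with $N(x)=\{0\}$ form $Z_0(g,h)$, for which we take $k=0$.

Let $(x,p)\in Z$ and $\dim N(x)=k\geq1$. After permuting the coordinates, the projection of $\R^{n-k}\times\R^k$ onto $\R^k$ is an isomorphism on $N(x)$. Write $x=(y,z)$. The projections of $\partial g(x)$ and $\partial h(x)$ to $\R^k$ have nonempty interiors. So the first contains a simplex with vertices $a,a+re_1,\dots,a+re_k$, where $a\in\Q^k$ and $0<r\in\Q$. The second contains a point $b\in\Q^k$.

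For $a'\in\R^k$ put
$$g_{a'}(y'):=\min_{z'\in\R^k}\big(g(y',z')-\la a',z'\ra\big),\qquad y'\in\R^{n-k},$$
and define $h_b$ likewise. These functions are convex, and they are finite by Notation~\ref{not}. If $a'$ is a vertex of our simplex, the minimum for $y'=y$ is attained at $z$. Hence
$$g_{a'}(y)=g(x)-\la a',z\ra,\qquad\partial g_{a'}(y)=\{\xi:\ (\xi,a')\in\partial g(x)\}.$$
The last set is a singleton, so $g_{a'}$ is differentiable at $y$. The same holds for $h_b$.

Put $\phi_i:=(g_a-g_{a+re_i})/r$ for $i=1,\dots,k$. Then $\phi_i(y)=z_i$, and the vectors $(-\nabla\phi_i(y),e_i)$ form a basis of $N(x)$. Consequently there is $s\in\R^k$ with
$$p=\Big(\nabla g_a(y)-\nabla h_b(y)-\sum_is_i\nabla\phi_i(y),\ a-b+s\Big).$$
Define
$$\tilde f(y',s'):=g_a(y')-h_b(y')-\sum_is_i'\phi_i(y').$$
Then $\nabla_s\tilde f(y,s)=-z$ and $\tilde f(y,s)=f(x)-\la a-b+s,z\ra$. So \eqref{red} holds with $\tilde f$ in place of $\tilde g-\tilde h$, with $p_0:=(0,a-b)$ and with $\zeta:=((y,s),\nabla\tilde f(y,s))$.

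It remains to write $\tilde f$ near $(y,s)$ as a difference of convex functions which are differentiable at $(y,s)$. The function $\vartheta(t):=\frac12\max\{t,0\}^2$ is convex, nondecreasing and $C^1$. Let $w$ be one of the functions $g_a,g_{a+re_i}$, and let $m\in\N$. On the open set where $s_i'>-m$ and $w>-m$,
$$s_i'w=\vartheta(s_i'+w+2m)-\big[\vartheta(s_i'+m)+\vartheta(w+m)+mw+ms_i'+m^2\big].$$
Both terms on the right are convex on $\R^n$ and differentiable at $(y,s)$. For large $m$ this gives the required $\tilde g$ and $\tilde h$. They depend only on the permutation and on $k,a,b,r,m$, so only countably many pairs occur.
\end{proof}

\subsection{Verification of Whitney's conditions}

We now sum $X_k$ and $\tau_{k,f}$ over the fibres of $P_k$, with the multiplicities given by $T$. That such sums have bounded variation is the familiar estimate for slices of normal currents (cf.\ \cite{AK00}). Proposition~\ref{key} allows us to recover the individual points of $Z_0$ from these sums.

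\begin{proposition}\label{second}
Let $g,h:\R^n\to\R$ be convex and $0\leq k\leq n$. Write $X:=X_k$, $P:=P_k$ and $\tau:=\tau_{k,f}$. Then there are $C^{1,1}$ functions $w_j$ on $\R^n$, $j\in\N$, and a set $Z'\subset Z_0$ with $\cH^n((P,\tau)(Z'))=0$ such that each $\zeta\in Z_0\setminus Z'$ satisfies
$$w_j(P(\zeta))=\tau(\zeta)\quad\text{and}\quad\nabla w_j(P(\zeta))=X(\zeta)\quad\text{for some }j.$$
\end{proposition}

\begin{proof}
Let $T_\delta$, $T$, $\theta$ and $\cR$ be as in Subsection~\ref{ss41}. The function $\tau$ is locally Lipschitz on $\R^{2n}$. It is differentiable at each point of $Z_0$, and there
\begin{equation}\label{leg}
d\tau=\la y,d\xi\ra-\la\sigma,ds\ra=\sum_iX^i\,dP^i,
\end{equation}
where $X^i$ and $P^i$ are the components of $X$ and $P$. In the same way, $\tau_{k,f^\delta}$ satisfies \eqref{leg} on the graph of $\nabla f^\delta$.

Put $dP:=dP^1\wedge\dots\wedge dP^n$ and $\iota:=\theta\operatorname{sign}\la\vec T,dP\ra$ on $\cR$, where $\vec T$ is the orientation of $T$. Let $Z_1$ and $Z_2$ be the subsets of $Z_0\cap\cR$ where $\iota=0$ and $\iota\neq0$, respectively. By \eqref{leg}, the tangential Jacobian of $(P,\tau)$ vanishes almost everywhere on $Z_1$. So $(P,\tau)(Z_1)$ is $\cH^n$-null by the area formula. The same formula shows that $\cH^n(Z_2\cap P^{-1}(A))=0$ whenever $|A|=0$. By Proposition~\ref{key}, the set
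$$Z':=(Z_0\setminus\cR)\cup Z_1\cup(Z_2\cap P^{-1}(A))$$
therefore has a null image under $(P,\tau)$ for every null set $A\subset\R^n$. Thus we need only consider points $\zeta\in Z_2$, and we may discard a null set of values $P(\zeta)$.

Call a pair $(U,V)$ of open balls in $\R^n$ with rational centres and radii \emph{admissible} if $Z$ does not meet the compact set $\{X\in\partial U,\ P\in\overline V\}$. Fix an admissible pair and put $\Omega:=\{X\in U,\ P\in V\}$. For a continuous function $\psi$ on $\R^{2n}$ define
$$\psi^\sharp(p):=\sum_{\zeta\in\cR\cap\Omega\cap P^{-1}(p)}\iota(\zeta)\psi(\zeta).$$
By the area formula, $\psi^\sharp\in L^1(V)$ and
$$\int_V\vf\,\psi^\sharp=(T\rest\Omega)(\psi\,\vf(P)\,dP),\qquad\vf\in C_c^\infty(V).$$

Let $\omega_i$ be the wedge product of the forms $dP^l$, $l\neq i$, with the sign chosen so that $dP^i\wedge\omega_i=dP$. Let $\vf\in C_c^\infty(V)$. By admissibility, the function $1_\Omega\,\vf(P)$ agrees near $Z$ with a smooth compactly supported function. Since $\partial T=0$, for smooth $\psi$ we get
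\begin{equation}\label{parts}
(T\rest\Omega)(\psi\,\partial_i\vf(P)\,dP)=-(T\rest\Omega)(\vf(P)\,d\psi\wedge\omega_i).
\end{equation}
Taking $\psi=1$, we see that $1^\sharp$ equals a constant $m$ almost everywhere on $V$. Taking $\psi=X^l$ and using $\|T\|(\Omega)<\infty$, we see that $X^\sharp\in BV(V)$.

By Fact~\ref{usc}, \eqref{parts} also holds for $T_\delta$ when $\delta$ is small. We use it with $\psi=\tau_{k,f^\delta}$, for which $d\psi\wedge\omega_i=X^i\,dP$ on $\spt T_\delta$. These functions converge to $\tau$ locally uniformly, and the masses of $T_\delta$ are locally uniformly bounded. Letting $\delta\to0$, we obtain
$$\int_V\tau^\sharp\,\partial_i\vf=-\int_V(X^i)^\sharp\,\vf.$$
So $\tau^\sharp\in W^{1,1}(V)$ and $\nabla\tau^\sharp=X^\sharp\in BV(V)$. If $m\neq0$, we apply Lemma~\ref{BH} to $\tau^\sharp/m$. Let $(w_j)$ consist of all functions obtained in this way from all admissible pairs.

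Finally, let $\zeta\in Z_2$ and $p:=P(\zeta)$. By Corollary~\ref{mink}~(ii) and Fact~\ref{gmt}~(ii), we can assume that $\zeta$ is isolated in $Z\cap P^{-1}(p)$. As $Z$ is closed, there is an admissible pair with $Z\cap\Omega\cap P^{-1}(p)=\{\zeta\}$. There are only countably many admissible pairs. So, unless $p$ belongs to a fixed null set, we have $m=\iota(\zeta)\neq0$ and, for some $j$,
$$w_j(p)=\tau^\sharp(p)/m=\tau(\zeta),\qquad\nabla w_j(p)=X^\sharp(p)/m=X(\zeta).$$
This completes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T_DC}]
It suffices to treat one of the sets $Y$ from Lemma~\ref{strata}. By \eqref{red}, $Y$ lies in an isometric image of $Z_0(\tilde g,\tilde h)$, which is $n$-rectifiable by Proposition~\ref{key}. This gives (i).

For (ii), apply Proposition~\ref{second} to $\tilde g$, $\tilde h$ and $k$. By \eqref{red}, the functions $w_j(\cdot-p_0)$ and the null set $(P,\tau)(Z')+(p_0,0)$ have the required property for all $(x,p)\in Y$.
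\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_main}]
We use the reduction to two parallel sections of $K$, as in \cite{ELR70,PZ07}. Put $n:=d-2$. Consider a segment in $\partial K$ with direction $e$. Any supporting hyperplane at its midpoint contains it. Let $\nu$ be an outer normal of such a hyperplane.

Some coordinate of $e$ is nonzero. Since $\nu\perp e$, some other coordinate of $\nu$ is nonzero. After permuting the coordinates and changing their signs, we can write points of $\R^d$ as $(p,\tau,s)\in\R^n\times\R\times\R$ in such a way that the $s$-coordinate of $e$ is positive and $\nu$ is a positive multiple of some vector $(x,-1,\beta)$.

Choose rational numbers $s_0<s_1$ such that the segment contains points $(p_i,\tau_i,s_i)$, $i=0,1$. Define finite convex functions on $\R^n$ by
$$g_i(x'):=\max\{\la x',p\ra-\tau:\ (p,\tau,s_i)\in K\},\qquad i=0,1.$$
For $x'=x$ the maximum is attained at $(p_i,\tau_i)$. Hence $p_i\in\partial g_i(x)$ and $\tau_i=\la x,p_i\ra-g_i(x)$. With $p:=p_1-p_0$ and $f:=g_1-g_0$, we get $(x,p)\in Z(g_1,g_0)$ and
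$$e=\Phi(p,\la x,p\ra-f(x)),\quad\text{where}\quad\Phi(p',\tau'):=\frac{(p',\tau',s_1-s_0)}{|(p',\tau',s_1-s_0)|}.$$

The mapping $\Phi$ is a smooth diffeomorphism of $\R^{n+1}$ onto an open hemisphere. Only countably many triples $(g_1,g_0,\Phi)$ occur. Apply Theorem~\ref{T_DC}~(ii) to each of them. Let $N$ be the union of the images under $\Phi$ of the exceptional sets, and let the surfaces $\Gamma_j$ be the images of the graphs of all the resulting $C^{1,1}$ functions.

If $e\notin N$, then $e=\Phi(p,w(p))$ for one of these functions $w$ with $\nabla w(p)=x$. So $e$ lies on the corresponding surface $\Gamma_j$. The tangent space at $e$ of the cone over $\Gamma_j$ is spanned by $e$ and the vectors $(v,\la x,v\ra,0)$, $v\in\R^n$. It therefore equals $\nu^\perp$, and $\Tan(\Gamma_j,e)=\{e,\nu\}^\perp$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{two}]
The points at which two given surfaces $\Gamma_i,\Gamma_j$ meet with different tangent spaces form a $(d-3)$-dimensional $C^1$ submanifold, possibly empty. Add all these $\cH^{d-2}$-null sets to $N$. For $e\in S(K)\setminus N$, Theorem~\ref{T_main} shows that the space $\{e,\nu\}^\perp$ is the same for all supporting hyperplanes containing a segment of $\partial K$ with direction $e$. Since $\nu\perp e$, the unit normal $\nu$ is determined up to sign.
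\end{proof}

\begin{proof}[Proof of Corollary~\ref{WDC}]
Locally, $f=g-h$ with $g,h$ convex on $\R^d$, and then $\partial f(x)\subset\partial g(x)-\partial h(x)$. By Theorem~\ref{T_DC}~(i) and Corollary~\ref{mink}~(ii), the closed set $\{(x,p):p\in\partial f(x)\}$ is $d$-rectifiable and has locally finite $\cH^d$-measure. By \cite[3.2.22]{Fed69}, its intersection with $\{|p|=r\}$ is $(d-1)$-rectifiable for almost every $r>0$. Choose such numbers $r_i\to0$.

Suppose that $f\geq0$ and $f(x)=0$. Then the convex set $\partial f(x)$ contains $0$. Therefore
$$\nor f\subset\bigcup_i\{(x,\nu)\in\R^d\times S^{d-1}:\ r_i\nu\in\partial f(x)\},$$
and each set on the right is $(d-1)$-rectifiable. The last assertion follows by taking for $f$ an aura of the given WDC set.
\end{proof}

\begin{thebibliography}{FPR17}

\bibitem[AK00]{AK00} L. Ambrosio, B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000), 1--80.

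\bibitem[Be63]{Be63} A. S. Besicovitch, \emph{On the set of directions of linear segments on a convex surface}, Proc. Sympos. Pure Math. VII, Amer. Math. Soc., 1963, 24--25.

\bibitem[BK02]{BK02} M. Bonk, B. Kleiner, \emph{Rigidity for quasi-M\"obius group actions}, J. Differential Geom. 61 (2002), 81--106.

\bibitem[CZ61]{CZ61} A. P. Calder\'on, A. Zygmund, \emph{Local properties of solutions of elliptic partial differential equations}, Studia Math. 20 (1961), 171--225.

\bibitem[ELR70]{ELR70} G. Ewald, D. G. Larman, C. A. Rogers, \emph{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika 17 (1970), 1--20.

\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[Fu89]{Fu89} J. H. G. Fu, \emph{Monge--Amp\`ere functions I}, Indiana Univ. Math. J. 38 (1989), 745--771.

\bibitem[FPR17]{FPR17} J. H. G. Fu, D. Pokorn\'y, J. Rataj, \emph{Kinematic formulas for sets defined by differences of convex functions}, Adv. Math. 311 (2017), 796--832.

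\bibitem[Gu01]{Gu01} C. E. Guti\'errez, \emph{The Monge--Amp\`ere Equation}, Birkh\"auser, 2001.

\bibitem[Ka68]{Ka68} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968), 153--155.

\bibitem[Kl57]{Kl57} V. L. Klee, \emph{Research problem no.~5}, Bull. Amer. Math. Soc. 63 (1957), 419.

\bibitem[Mc60]{Mc60} T. J. McMinn, \emph{On the line segments of a convex surface in $E_3$}, Pacific J. Math. 10 (1960), 943--946.

\bibitem[Mi62]{Mi62} G. J. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962), 341--346.

\bibitem[PZ07]{PZ07} D. Pavlica, L. Zaj\'\i\v cek, \emph{On the directions of segments and $r$-dimensional balls on a convex surface}, J. Convex Anal. 14 (2007), 149--167.

\bibitem[PR13]{PR13} D. Pokorn\'y, J. Rataj, \emph{Normal cycles and curvature measures of sets with d.c.\ boundary}, Adv. Math. 248 (2013), 963--985.

\bibitem[RZ25]{RZ25} J. Rataj, L. Zaj\'\i\v cek, \emph{A characterization of the local structure of two-dimensional sets with positive reach}, arXiv:2512.17606.

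\bibitem[Ro70]{Ro70} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\bibitem[Sch14]{Sch14} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem[St70]{St70} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem[Za79]{Za79} L. Zaj\'\i\v cek, \emph{On the differentiation of convex functions in finite and infinite dimensional spaces}, Czechoslovak Math. J. 29 (1979), 340--348.

\end{thebibliography}

\end{document}
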